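\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[paper=a4paper,margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\title{\bf The correlation inequality for unimodal elliptical distributions with an application to simultaneous score tests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Simultaneous procedures are often calibrated as if different groups of statistics were uncorrelated. Under normality, Royen's Gaussian correlation inequality shows that this is conservative for symmetric convex acceptance regions. In 1972, Das Gupta, Eaton, Olkin, Perlman, Savage and Sobel raised the question for elliptically contoured distributions, and answered it when one of two groups is a single variable. We prove the inequality for every unimodal elliptical distribution. The dimensions of the groups, the cross-covariance and the symmetric convex sets are arbitrary, and the probability is monotone as the cross-covariance is scaled. It follows that the inequality holds for any elliptical distribution once two of its coordinates are left unconstrained. The proof combines a Legendre transform in the critical values with Hodge--Riemann relations of degree two. We apply the result to groups of score statistics in linear models. For non-unimodal distributions with fewer than two unconstrained coordinates, the question remains open.
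\end{abstract}

\section{Introduction}\label{sec:intro}

Probability inequalities for symmetric convex sets are a basic tool of simultaneous inference. A confidence rectangle, a confidence ellipsoid and the acceptance region of a two-sided max-type test are all sets of this kind. When several are used together, their joint probability depends on the correlations between them, and one would like to know the least favourable case. For a normal vector split into two blocks, the answer is that the blocks should be uncorrelated. This was shown by \citet{khatri} and \citet{sidak} when one block is a scalar, by \citet{pitt} for sets in the plane, and by \citet{royen} in general.

The question is not specific to the normal law. \citet{dasgupta} proved that, under any elliptically contoured density, the probability of the product of a symmetric convex set and a symmetric interval increases when their cross-covariance is scaled up. They raised the corresponding problem for two blocks of arbitrary dimensions. We call it the \emph{elliptical correlation conjecture}; see \citet{ssz} for its history. Its normal case is the Gaussian correlation conjecture.

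Royen's theorem passes to scale mixtures of normal laws by conditioning on the scale. Many elliptical distributions of statistical interest are not such mixtures. Sample correlations between a normal response and fixed predictors have a compactly supported elliptical law under the null hypothesis. So does a normal vector conditioned on a bound for its Mahalanobis norm, as in rerandomisation \citep{morgan}. A Gaussian inequality controls only an average over the radii of concentric ellipsoids, whereas these examples call for control of each ellipsoid.

We prove the conjecture for the uniform distribution on an ellipsoid, and hence for all unimodal elliptical distributions. Instead of determining the sign of the derivative of the probability, we maximise its logarithm over the critical values, subject to a linear penalty. We show that the maximum is convex in the scatter matrix. With a suitable penalty it is also even in the cross-covariance, and an even convex function is smallest at zero. The argument does not use Royen's theorem, which it contains as a special case.

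Our result differs from other extensions of that theorem. \citet{ent} treat Gaussian mixtures. The work on inverse Brascamp--Lieb inequalities described in \citet{mnt} replaces symmetry by a condition on barycentres, but keeps the Gaussian measure. \citet{jin} pass from a Gaussian comparison, due to \citet{mulgund}, to a comparison at each radius, but their problem concerns one-sided maxima and the regular simplex. Our method has two antecedents. The first is the identity of \citet{plackett} in its elliptical form \citep{jpp}. The second is the proof of the Hodge--Riemann relations for simple polytopes by \citet{mcmullen} and \citet{timorin}; see also \citet{ahk}. From there we take the principle that definiteness of a form on all facets prevents the form of the whole from degenerating.

Section~\ref{sec:frame} fixes the framework, and Section~\ref{sec:main} states the inequality and its consequences. Section~\ref{sec:convex} presents the convexity property behind it. Section~\ref{sec:score} contains the application, and Section~\ref{sec:concl} concludes. The proofs of the theorem and the propositions are in Appendix~\ref{sec:app}.

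\section{Unimodal elliptical distributions}\label{sec:frame}

Let $X=(X_1,X_2)\in\R^{p_1}\times\R^{p_2}$, $p=p_1+p_2$, have the density
\begin{equation}\label{eq:density}
|\Sigma|^{-1/2}\,\psi(x^\top\Sigma^{-1}x),\qquad x\in\R^p,
\end{equation}
where the scatter matrix $\Sigma$ is positive definite. We denote this law by $P_\Sigma$, and call it \emph{unimodal} if the generator $\psi:(0,\infty)\to[0,\infty)$ is nonincreasing. No moments, smoothness or log-concavity are required. Examples are the normal, Student, power exponential and radially truncated normal laws, and the laws with $\psi(q)\propto(1-q)^b\mathbf{1}\{q<1\}$, $b\geqslant0$.

Partition $\Sigma$ in accordance with $X$ and put
\begin{equation}\label{eq:path}
\Sigma_t=\begin{pmatrix}\Sigma_{11}&t\Sigma_{12}\\ t\Sigma_{21}&\Sigma_{22}\end{pmatrix}.
\end{equation}
This matrix is positive definite on an open interval containing $[-1,1]$. A set $A$ is symmetric if $A=-A$. The conjecture asserts that
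\begin{equation}\label{eq:conj}
P_{\Sigma}(A\times B)\geqslant P_{\Sigma_0}(A\times B)
\end{equation}
for all symmetric convex $A\subset\R^{p_1}$ and $B\subset\R^{p_2}$, with the same generator on both sides.

Under normality, the right side of \eqref{eq:conj} is the product of the marginal probabilities. In general it cannot be replaced by that product. For the uniform law on a disc, two wide orthogonal slabs of probability $1-\epsilon$ have disjoint complements in the disc. Their intersection has probability $1-2\epsilon<(1-\epsilon)^2$.

\section{The correlation inequality}\label{sec:main}

\begin{theorem}\label{thm:main}
Suppose that $\psi$ is nonincreasing. For all $p_1,p_2\geqslant1$, every positive definite $\Sigma$ and all symmetric convex sets $A\subset\R^{p_1}$ and $B\subset\R^{p_2}$, the function
\[
t\longmapsto P_{\Sigma_t}(A\times B)
\]
is nondecreasing on $[0,1]$. In particular, \eqref{eq:conj} holds.
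\end{theorem}

A product of symmetric convex sets is symmetric and convex. We can therefore apply Theorem~\ref{thm:main} to one block and the union of the others, and repeat this for each block in turn.

\begin{corollary}\label{cor:blocks}
Suppose that $\psi$ is nonincreasing and that $X$ consists of $r$ blocks. For symmetric convex sets $A_1,\dots,A_r$ of the corresponding dimensions,
\[
P_\Sigma(A_1\times\dots\times A_r)\geqslant
P_{\mathrm{diag}(\Sigma_{11},\dots,\Sigma_{rr})}(A_1\times\dots\times A_r).
\]
\end{corollary}

The theorem also has a geometric form. Let $Z$ be a spherically distributed vector in $\R^n$, $n\geqslant p$, and let $Z'$ consist of its first $p$ coordinates. If $Z$ is uniform on the unit ball or the unit sphere, then $Z'$ has a density on the unit ball proportional to
\begin{equation}\label{eq:proj}
(1-|x|^2)^{(n-p)/2}\qquad\text{or}\qquad(1-|x|^2)^{(n-p-2)/2},
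\end{equation}
respectively, the latter for $n>p$. The first law is always unimodal, and the second is unimodal when $n\geqslant p+2$.

Let the columns of $O_1$ and $O_2$ be orthonormal bases of two subspaces, and put $O=(O_1,O_2)$ and $\Sigma=O^\top O$. Then $O^\top Z$ has the law of $\Sigma^{1/2}Z'$. The matrix $\Sigma$ may be singular, but $\Sigma_t$ is positive definite for $0\leqslant t<1$. For a closed set $K$, the portmanteau theorem gives $P(\Sigma^{1/2}Z'\in K)\geqslant\limsup_{t\uparrow1}P(\Sigma_t^{1/2}Z'\in K)$. Theorem~\ref{thm:main} and mixing over the radius now yield the following.

\begin{corollary}\label{cor:geom}
Let $E_1,E_2\subset\R^n$ be subspaces of dimensions $p_1,p_2$, with orthogonal projections $\Pi_1,\Pi_2$. Let $A\subset E_1$ and $B\subset E_2$ be closed, symmetric and convex. Over all rotations of the pair $(E_2,B)$, the probability
\[
P(\Pi_1Z\in A,\ \Pi_2Z\in B)
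\]
is smallest when $E_2\perp E_1$, in each of the following cases:
\begin{enumerate}
\item[(i)] $Z$ is uniform on a centred ball and $n\geqslant p_1+p_2$;
\item[(ii)] $Z$ has any spherical distribution and $n\geqslant p_1+p_2+2$.
\end{enumerate}
\end{corollary}

\section{Convexity in the scatter matrix}\label{sec:convex}

We work with a smooth version of the volume of a polytope inside an ellipsoid. Let $\Phi_0=\varphi$ be the standard normal density and $\Phi_{j+1}(u)=\int_{-\infty}^u\Phi_j$, so that $\Phi_1=\Phi$ is the normal distribution function. Fix arbitrary vectors $v_1,\dots,v_m\in\R^p$. In this section, $\Sigma_t=\Sigma_0+tC$ is any line of symmetric matrices that are positive definite for $t$ in an open interval $I$. For $z=(y,s)\in\R^m\times\R$, define
\begin{equation}\label{eq:U}
U_t(z)=|\Sigma_t|^{-1/2}\int_{\R^p}\Phi(s-x^\top\Sigma_t^{-1}x)\prod_{j=1}^m\Phi(y_j-v_j^\top x)\,dx.
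\end{equation}
Here the $y_j$ are critical values and $s$ is a squared radius.

\begin{proposition}\label{prop:convex}
For every $a\in(0,\infty)^{m+1}$ and $t\in I$, the function $\log U_t(z)-a^\top z$ is strictly concave in $z$ and attains its maximum. The function
\[
G_a(t)=\max_{z\in\R^{m+1}}\{\log U_t(z)-a^\top z\}
\]
is convex on $I$.
\end{proposition}

The maximisation matters, since $\log U_t(z)$ need not be convex in $t$ for fixed $z$. To prove Proposition~\ref{prop:convex} we count negative eigenvalues. For a smooth function $f$ on $\R^k$, a point $z$ and real polynomials $P,Q$ in $k$ variables, set
\begin{equation}\label{eq:form}
\langle P,Q\rangle_{f,z}=\{P(\partial)Q(\partial)f\}(z).
\end{equation}
We identify $P$ with the differential operator $P(\partial)$. Let $\cP_r$ be the space of polynomials of degree at most $r$. The \emph{index} of $f$ at $z$ is the largest dimension of a subspace of $\cP_2$ on which \eqref{eq:form} is negative definite.

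\begin{proposition}\label{prop:index}
For all $v_1,\dots,v_m\in\R^p$, the function
\begin{equation}\label{eq:V}
V(y,s)=\int_{\R^p}\Phi_3(s-|x|^2)\prod_{j=1}^m\Phi(y_j-v_j^\top x)\,dx
\end{equation}
has index at most $m+1$ at every point.
\end{proposition}

By Plackett's identity, the Hessian of $\log U_t(z)$ in $(z,t)$ is, up to a positive factor, a Schur complement in a Gram matrix of the form \eqref{eq:form}. It therefore has at most $m+1$ negative eigenvalues. Concavity in $z$ accounts for all of them, and this forces $G_a''\geqslant0$.

\section{Application to simultaneous score tests}\label{sec:score}

Consider the linear model $Y=W\gamma+D\beta+e$ with $n$ observations. The matrix $W$ contains nuisance covariates, and $e$ has a spherical density, for example $N(0,\sigma^2I_n)$ with unknown $\sigma^2$. Let $\Pi$ project onto the orthogonal complement of the columns of $W$, and let $\nu$ be its rank. Suppose that $\Pi D$ has full column rank $p\leqslant\nu-2$. The score statistics for $\beta=0$ are proportional to
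\[
S=D^\top\Pi Y/|\Pi Y|.
\]
If the columns of $\Pi D$ have unit length, the entries of $S$ are partial correlations with the response.

Divide the predictors into $r$ groups of sizes $p_1,\dots,p_r$. Group $j$ is declared significant if $\|S_j\|_j>c_j$, where $\|\cdot\|_j$ is any seminorm. This covers max-type and quadratic statistics, as well as maxima over families of contrasts. Under $\beta=0$, the vector $\Pi Y/|\Pi Y|$ is uniform on the unit sphere of a space of dimension $\nu$. By \eqref{eq:proj}, $S$ is unimodal elliptical with $\Sigma=D^\top\Pi D$. Its support is compact, so it is not a normal scale mixture, even when the errors are normal.

Let $\Theta_j$ be uniform on the unit sphere of $\R^{p_j}$, and let $(R_1,\dots,R_{r+1})$ be Dirichlet with parameters $(p_1/2,\dots,p_r/2,(\nu-p)/2)$, all independent. Under the block diagonal scatter matrix, $S$ has the law of $(R_j^{1/2}\Sigma_{jj}^{1/2}\Theta_j)_{j\leqslant r}$. Write $F_j$ for the distribution function of $\|\Sigma_{jj}^{1/2}\Theta_j\|_j$. Corollary~\ref{cor:blocks} gives, under $\beta=0$,
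\begin{equation}\label{eq:score}
P\big(\|S_j\|_j\leqslant c_j\ \text{for all }j\big)\geqslant
\mathbb{E}\prod_{j=1}^rF_j\big(c_jR_j^{-1/2}\big).
\end{equation}
Critical values that make the right side equal to $1-\alpha$ thus control the family-wise error rate under the global null hypothesis, whatever the correlations between groups. The bound is attained when the groups are orthogonal after adjustment for $W$.

\section{Conclusions}\label{sec:concl}

Uncorrelated blocks are least favourable for symmetric convex regions under every unimodal elliptical distribution. They are also least favourable under an arbitrary elliptical distribution with two unconstrained coordinates, however large the blocks are.

We have not proved the conjecture for every generator. By mixing over the radius, the unrestricted statement amounts to Corollary~\ref{cor:geom}(ii) with $n=p_1+p_2$. The obstacle is that the spherical measure of a polytope need not be log-concave in the critical values, and then it cannot be recovered from its Legendre transform.

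\appendix
\section{Appendix}\label{sec:app}

We use two classical facts. First, marginals of log-concave functions are log-concave \citep{prekopa}. Second, if a probability density on $\R^p$ is proportional to $e^{-\phi}$ with $\phi\in C^2$ and $\nabla^2\phi$ positive definite, then
\begin{equation}\label{eq:BL}
\mathrm{Var}(h)\leqslant\mathbb{E}\{\nabla h^\top(\nabla^2\phi)^{-1}\nabla h\}
\end{equation}
for every square integrable $h\in C^1$ \citep[Theorem 4.1]{bl}.

\subsection{Hodge--Riemann relations for smooth functions}

Let $f$ be positive and smooth on $\R^k$. We say that $f$ \emph{satisfies} (H) \emph{at} $z$ if, for $r=1$ and $r=2$,
\[
(-1)^r\langle P,P\rangle_{f,z}>0\quad\text{for every nonzero }P\in\cP_r\text{ orthogonal to }\cP_{r-1}.
\]
Orthogonality refers to the form \eqref{eq:form}. Let $\cH_k$ be the class of positive smooth functions that satisfy (H) everywhere. For $k=1$ this is a local form of strict total positivity of order three \citep{karlin}.

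Since $\langle1,1\rangle_{f,z}>0$, condition (H) says that the form is nondegenerate, with exactly $k$ negative eigenvalues, on both $\cP_1$ and $\cP_2$. It is therefore an open condition on the derivatives of $f$ at $z$ up to order four. It is invariant under invertible affine changes of variables. It is also invariant under multiplication of $f$ by $ce^{b^\top z}$ with $c>0$, which amounts to replacing $P(\partial)$ by $P(\partial+b)$.

Put $\ell=\log f$ and $H=\nabla^2\ell(z)$. For a symmetric matrix $M$ write $M(\partial)=\sum M_{ij}\partial_i\partial_j$. Then (H) holds at $z$ if and only if $H$ is negative definite and
\begin{equation}\label{eq:crit}
M(\partial)^2\ell-\{\nabla M(\partial)\ell\}^\top H^{-1}\{\nabla M(\partial)\ell\}+2\tr\{(MH)^2\}>0
\end{equation}
at $z$ for all symmetric $M\neq0$. To check this, normalise so that $f(z)=1$ and $\nabla\ell(z)=0$. For $P=M(\partial)+b^\top\partial+c$,
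\[
\langle P,P\rangle_{f,z}=M(\partial)^2\ell+2\tr\{(MH)^2\}+2b^\top\nabla M(\partial)\ell+b^\top Hb+\{c+\tr(MH)\}^2 .
\]
Orthogonality to $\cP_0$ means $c=-\tr(MH)$. Orthogonality to $\cP_1$ means in addition that $Hb=-\nabla M(\partial)\ell$. This gives the criterion. In particular, $e^{-|z|^2/2}$ belongs to $\cH_k$.

\begin{lemma}\label{lem:cross}
Let $F$ be positive and smooth on $\R^k$, and let $e\in[0,\infty)^k$ be nonzero. Suppose that $\partial_iF\in\cH_k$ whenever $e_i>0$. If $F$ satisfies {\rm(H)} at $z$, then it satisfies {\rm(H)} at $z+\tau e$ for all $\tau>0$.
\end{lemma}

\begin{proof}
Otherwise, by openness, there is a first $\tau_0>0$ at which (H) fails. By continuity of eigenvalues, the form of $F$ at $z_0=z+\tau_0e$ is degenerate on $\cP_1$ or on $\cP_2$. Take the least $r$ for which it is degenerate on $\cP_r$, and a nonzero $P\in\cP_r$ orthogonal to all of $\cP_r$.

The form is nondegenerate on $\cP_{r-1}$ near $z_0$. Hence there is a smooth family $P_\tau\in P+\cP_{r-1}$, with $P_{\tau_0}=P$, such that $P_\tau$ is orthogonal to $\cP_{r-1}$ at $z+\tau e$. The function
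\[
b(\tau)=(-1)^r\langle P_\tau,P_\tau\rangle_{F,z+\tau e}
\]
is positive just before $\tau_0$ and vanishes at $\tau_0$. So $b'(\tau_0)\leqslant0$. Since $P$ is orthogonal to $\cP_r$ at $z_0$, the derivative of $P_\tau$ does not contribute to $b'(\tau_0)$, and
\begin{equation}\label{eq:bprime}
b'(\tau_0)=\sum_ie_i(-1)^r\langle P,P\rangle_{\partial_iF,z_0}.
\end{equation}
For $Q\in\cP_{r-1}$ we have $\langle P,Q\rangle_{\partial_iF,z_0}=\langle P,Q\partial_i\rangle_{F,z_0}=0$. By (H) for $\partial_iF$, every term of \eqref{eq:bprime} with $e_i>0$ is positive. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:one}
For $j\geqslant1$, as $u\to-\infty$,
\begin{equation}\label{eq:limit}
\frac{\Phi_j(u+d)e^{ud}}{\Phi_j(u)}\longrightarrow e^{-d^2/2}
\end{equation}
uniformly in $d\in\R$, together with each derivative in $d$. Moreover, $\Phi_j\in\cH_1$ for all $j\geqslant0$.
\end{lemma}

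\begin{proof}
We have $(j-1)!\,\Phi_j(u)=\int_0^\infty\tau^{j-1}\varphi(u-\tau)\,d\tau$. The left side of \eqref{eq:limit} is therefore $\int e^{-(d-\tau)^2/2}\mu_u(d\tau)$, where
\[
\mu_u(d\tau)=\frac{\tau^{j-1}e^{u\tau}\,d\tau}{\int_0^\infty r^{j-1}e^{ur-r^2/2}\,dr},\qquad\tau>0.
\]
For $u<0$ this is a gamma law with rate $|u|$, multiplied by a constant that tends to one as $u\to-\infty$. Each derivative of $e^{-d^2/2}$ is bounded and uniformly continuous, so \eqref{eq:limit} follows. By invariance and openness, $\Phi_j$ satisfies (H) at all sufficiently negative points. Since $\Phi_0\in\cH_1$ and $\Phi_j'=\Phi_{j-1}$, Lemma~\ref{lem:cross} and induction complete the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:index}}

Put $w=\Phi_3$, $k=p+m+1$ and
\[
f_0(x,y,s)=w(s-|x|^2)\prod_{j=1}^m\varphi(y_j-v_j^\top x).
\]
Each ratio $w^{(i)}(u)/w(u)$ has at most polynomial growth. This is clear as $u\to\infty$, and follows from \eqref{eq:limit} as $u\to-\infty$. Thus every derivative of $f_0$ is bounded in modulus by a polynomial times $f_0$. Also, $f_0$ decays faster than any power of $|(x,y)|$, locally uniformly in $s$. These bounds justify differentiation under the integrals below.

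\medskip\noindent\emph{Step 1: local coordinates.}
Fix $z=(x,y,s)$ and $\lambda>0$. Put $u=s-|x|^2$ and $c_j=v_j^\top x-y_j$. To a displacement $(x',y',s')$ assign the coordinates
\[
\theta=(\xi,\eta,\zeta)=\Lambda(x',y',s')=\Big(\sqrt{2\lambda}\,x',\ (y_j'-v_j^\top x')_{j\leqslant m},\ s'-2x^\top x'\Big).
\]
The linear map $\Lambda$ is invertible. Direct substitution gives
\begin{equation}\label{eq:local}
f_0(z+\Lambda^{-1}\theta)=f_0(z)\,e^{\kappa(\theta)}g(\theta),\qquad\kappa(\theta)=\lambda\zeta+\sum_jc_j\eta_j,
\end{equation}
where
\begin{equation}\label{eq:g}
g(\theta)=\Gamma\Big(\zeta-\frac{|\xi|^2}{2\lambda}\Big)e^{-|\xi|^2/2-|\eta|^2/2},\qquad
\Gamma(d)=\frac{w(u+d)e^{-\lambda d}}{w(u)}.
\end{equation}

\medskip\noindent\emph{Step 2: $f_0\in\cH_k$.}
Choose $\lambda=w'(u)/w(u)$. It suffices to verify \eqref{eq:crit} for $\ell=\log g$ at zero. Denote the second, third and fourth derivatives of $\log w$ at $u$ by $-h$, $\rho_3$ and $\rho_4$. By Lemma~\ref{lem:one}, $h>0$. With $q=|\xi|^2/(2\lambda)$,
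\[
\ell(\theta)=-\frac{|\xi|^2+|\eta|^2+h\zeta^2}{2}
+\Big(h\zeta q+\frac{\rho_3\zeta^3}{6}\Big)
+\Big(\frac{\rho_4\zeta^4}{24}-\frac{\rho_3\zeta^2q}{2}-\frac{hq^2}{2}\Big)+O(|\theta|^5).
\]
So $H$ is negative definite. Write $a=M_{\zeta\zeta}$, $b=M_{\xi\zeta}$, $N=M_{\xi\xi}$ and $\tau=\tr(N)/\lambda$. The three terms of \eqref{eq:crit} are
\begin{align*}
M(\partial)^2\ell&=\rho_4a^2-2\rho_3a\tau-\frac{4\rho_3}{\lambda}|b|^2-h\tau^2-\frac{2h}{\lambda^2}\tr(N^2),\\
-\{\nabla M(\partial)\ell\}^\top H^{-1}\{\nabla M(\partial)\ell\}&=\frac{(\rho_3a+h\tau)^2}{h}+\frac{4h^2}{\lambda^2}|b|^2,\\
2\tr\{(MH)^2\}&=2h^2a^2+4h|b|^2+2\tr(N^2)+R_\eta .
\end{align*}
Here $R_\eta$ is a positively weighted sum of the squares of all entries of $M$ with an $\eta$ index. The terms in $\tau$ cancel, and the sum is
\[
\Big(\rho_4+\frac{\rho_3^2}{h}+2h^2\Big)a^2
+4\Big(h+\frac{h^2}{\lambda^2}-\frac{\rho_3}{\lambda}\Big)|b|^2
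+2\Big(1-\frac{h}{\lambda^2}\Big)\tr(N^2)+R_\eta .
\]
The first bracket is positive by \eqref{eq:crit} for $w\in\cH_1$. The second equals $-(\log w')''(u)$, which is positive because $w'=\Phi_2\in\cH_1$. The third equals $w''(u)/\{\lambda^2w(u)\}>0$. Hence $f_0\in\cH_k$. In particular, $f_0$ is log-concave.

\medskip\noindent\emph{Step 3: integration over orthants.}
For a subset $J$ of the $p+m$ coordinates $(x,y)$, let
\[
F_J(z)=\int_{(0,\infty)^J}f_0\Big(z-\sum_{i\in J}r_i\mathbf{e}_i\Big)\,dr,
\]
where the $\mathbf{e}_i$ are coordinate vectors. We show by induction on $|J|$ that $F_J\in\cH_k$. Step 2 covers $J=\emptyset$. For $i\in J$ we have $\partial_iF_J=F_{J\setminus\{i\}}\in\cH_k$.

Define $e$ to be $1$ on the $x$ coordinates in $J$, to be $1+\max_j\|v_j\|_1$ on the $y$ coordinates in $J$, and to be zero elsewhere. By Lemma~\ref{lem:cross}, it suffices to show that, for each fixed $z$, the function $F_J$ satisfies (H) at $z_T=z-Te$ for large $T$. Apply Step 1 at $z_T$, choosing $\lambda$ as follows.
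\begin{enumerate}
\item[(a)] If $J$ contains no $x$ coordinate, then $u$ does not depend on $T$. Take $\lambda=w'(u)/w(u)$. The function $g_T=g$ in \eqref{eq:g} does not depend on $T$, has bounded derivatives, and satisfies (H) at zero by Step 2.
\item[(b)] Otherwise $-u$ grows like a positive multiple of $T^2$. Take $\lambda=-u$. By Lemma~\ref{lem:one}, the function $g_T$ in \eqref{eq:g} converges to $e^{-|\theta|^2/2}$ uniformly on $\R^k$, together with each derivative. The polynomial factors in $\xi$ arising from the chain rule are absorbed by $e^{-|\xi|^2/2}$.
\end{enumerate}

For $i\in J$ put $d_i=\Lambda\mathbf{e}_i$ and $\kappa_i=\kappa(d_i)$. If $i$ is the coordinate $y_j$, then $|d_i|=1$ and $\kappa_i=c_j\geqslant T-O(1)$. If $i$ is the coordinate $x_l$, we are in case (b), and
\[
|d_i|^2=2\lambda+\sum_jv_{jl}^2+4x_l^2=O(T^2),\qquad
\kappa_i=-2\lambda x_l-\sum_jc_jv_{jl}.
\]
Here $x_l=-T+O(1)$ and $c_j=O(T)$, so $\kappa_i$ grows like a positive multiple of $T^3$. In all cases, $\kappa_i>0$ for large $T$ and $d_i/\kappa_i\to0$. By \eqref{eq:local},
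\[
F_J(z_T+\Lambda^{-1}\theta)=\frac{f_0(z_T)e^{\kappa(\theta)}}{\prod_{i\in J}\kappa_i}
\int_{(0,\infty)^J}e^{-\sum_ir_i}\,g_T\Big(\theta-\sum_{i\in J}r_i\frac{d_i}{\kappa_i}\Big)\,dr .
\]
By dominated convergence, the derivatives of the last integral at $\theta=0$ converge to those of $\lim_Tg_T$. This limit satisfies (H) at zero. Invariance and openness give (H) for $F_J$ at $z_T$ when $T$ is large, which completes the induction.

\medskip\noindent\emph{Step 4: removal of the $x$ coordinates.}
Let $V^{(0)}=F_J$ with $J$ the set of all $p+m$ coordinates. Define $V^{(l)}$ from $V^{(l-1)}$ by letting $x_l\to\infty$. Derivatives in the remaining variables converge as well, and $V^{(p)}=V$. By Step 3, $V^{(0)}$ has index $k$ everywhere. We show by induction that $V^{(l)}$ has index at most $k-l$.

Write $F=V^{(l-1)}$ and $f=\partial_{x_l}F$, and fix the remaining variables $z'$. As a function of $x_l$, $f$ is positive, integrable and, by Pr\'ekopa's theorem, log-concave. Hence $\partial_{x_l}f/f\leqslant-c$ for some $c>0$ and all large $x_l$.

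The function $f$ is an integral of translates of $f_0$. For any polynomial $P$, the Cauchy--Schwarz inequality bounds $\{P(\partial)f\}^2/f$ by the same integral of $\{P(\partial)f_0\}^2/f_0$. The latter is at most a polynomial times $f_0$, so
\[
\int_{\R}\frac{\{P(\partial)f\}^2}{f}\,dx_l<\infty .
\]
Summing over a basis of $\cP_2$, we find a sequence $x_l\to\infty$ along which $P(\partial)f/\sqrt f\to0$ for all $P\in\cP_2$.

Let $\mathcal{E}$ be a space of polynomials of degree at most two on which the form of $V^{(l)}$ at $z'$ is negative definite. For $P\in\mathcal{E}$ and $b\in\R$, put $\widetilde P=P+bf(x_l,z')^{-1/2}\partial_{x_l}$, where the coefficient is frozen at the point $(x_l,z')$. Then
\[
\langle\widetilde P,\widetilde P\rangle_{F,(x_l,z')}
=\langle P,P\rangle_{F,(x_l,z')}+2b\,\frac{P(\partial)f}{\sqrt f}+b^2\,\frac{\partial_{x_l}f}{f}.
\]
Along the sequence, the first term tends to $\langle P,P\rangle_{V^{(l)},z'}$, the second tends to zero, and the third is at most $-cb^2$. The expression is thus eventually negative definite in $(P,b)$. Therefore $\dim\mathcal{E}+1\leqslant k-l+1$. Taking $l=p$ proves the proposition. \qed

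\subsection{Proof of Proposition \ref{prop:convex}}

Write $L(z,t)=\log U_t(z)$, and let $e^{-\phi(x,z)}$ be the integrand of \eqref{eq:U}. We have $(\log\Phi)'>0$ and $(\log\Phi)''<0$. The second derivative of $\phi$ in a direction $(x',y',s')$ is therefore a positively weighted sum of
\[
x'^\top\Sigma_t^{-1}x',\qquad(s'-2x^\top\Sigma_t^{-1}x')^2,\qquad(y_j'-v_j^\top x')^2,\quad j\leqslant m.
\]
So the Hessian of $\phi$ in $(x,z)$ is positive definite. For a direction $\omega\neq0$ in the $z$ space, \eqref{eq:BL} gives
\[
-\partial_\omega^2L=\mathbb{E}\phi_{\omega\omega}-\mathrm{Var}(\phi_\omega)
\geqslant\mathbb{E}\big(\phi_{\omega\omega}-\phi_{\omega x}\phi_{xx}^{-1}\phi_{x\omega}\big)>0,
\]
where expectations refer to the density in $x$ proportional to $e^{-\phi}$. Hence $L_{zz}$ is negative definite.

For $a\in(0,\infty)^{m+1}$, Fubini's theorem shows that $\int U_t(z)e^{-a^\top z}dz$ is a finite multiple of
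\[
\int\exp\Big(-a_{m+1}x^\top\Sigma_t^{-1}x-\sum_{j\leqslant m}a_jv_j^\top x\Big)dx<\infty .
\]
A positive integrable log-concave function tends to zero at infinity, so the maximum defining $G_a(t)$ is attained. The maximiser is the unique solution of $L_z=a$. It is smooth in $t$ by the implicit function theorem, and at this point
\begin{equation}\label{eq:Gpp}
G_a''(t)=L_{tt}-L_{tz}L_{zz}^{-1}L_{zt}.
\end{equation}

Define $V_t$ by replacing the first factor $\Phi$ in \eqref{eq:U} with $\Phi_3$, so that $U_t=\partial_s^2V_t$. The substitution $x\mapsto\Sigma_t^{1/2}x$ puts $V_t$ in the form \eqref{eq:V}. By Proposition~\ref{prop:index}, its index is at most $m+1$.

For $K_t(x,s)=|\Sigma_t|^{-1/2}\Phi_3(s-x^\top\Sigma_t^{-1}x)$ we have the Plackett identity
\[
\partial_t\partial_sK_t=\tfrac14\sum_{i,j}C_{ij}\partial_{x_i}\partial_{x_j}K_t .
\]
Indeed, with $u=s-x^\top\Sigma_t^{-1}x$, both sides equal
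\[
|\Sigma_t|^{-1/2}\Big\{\Phi_1(u)\,x^\top\Sigma_t^{-1}C\Sigma_t^{-1}x-\tfrac12\Phi_2(u)\tr(C\Sigma_t^{-1})\Big\}.
\]
Integrating by parts twice in $x$ gives
\[
\partial_t\partial_sV_t=\delta V_t,\qquad\text{where}\quad\delta=\tfrac14\sum_{i,j=1}^m(v_i^\top Cv_j)\,\partial_{y_i}\partial_{y_j}.
\]
The operator $\delta$ does not depend on $t$ or $z$. Consequently $\partial_tU_t=\partial_s\delta V_t$ and $\partial_t^2U_t=\delta^2V_t$.

Under the form of $V_t$ at $z$, the polynomials $\partial_s,\ \partial_s\partial_{z_1},\dots,\partial_s\partial_{z_{m+1}},\ \delta$ in $\cP_2$ thus have the Gram matrix
\[
\begin{pmatrix}U&(\nabla U)^\top\\ \nabla U&\nabla^2U\end{pmatrix},
\]
where $U=U_t(z)$ and $\nabla$ is taken in $(z,t)$. This matrix has at most $m+1$ negative eigenvalues. Taking Schur complements twice, we see that it is congruent to
\[
U\cdot\mathrm{diag}\big(1,\ L_{zz},\ L_{tt}-L_{tz}L_{zz}^{-1}L_{zt}\big).
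\]
The block $L_{zz}$ already has $m+1$ negative eigenvalues, so the last entry is nonnegative. By \eqref{eq:Gpp}, $G_a$ is convex. \qed

\subsection{Proof of Theorem \ref{thm:main}}

Let $\Sigma_t$ be as in \eqref{eq:path}. Suppose that $v_1,\dots,v_m$ come in opposite pairs, each lying in $\R^{p_1}\times\{0\}$ or in $\{0\}\times\R^{p_2}$. Let $z^*=(y^*,s^*)$ have equal $y$ coordinates within each pair. Fix $0\leqslant t_1<t_2\leqslant1$, and choose
\[
a=\nabla_z\log U_{t_2}(z^*).
\]
All entries of $a$ are positive, and $z^*$ is the maximiser in the definition of $G_a(t_2)$.

The substitution $x\mapsto-x$ shows that $U_{t_2}$ is unchanged when the two $y$ coordinates are interchanged in every pair at once. This interchange fixes $z^*$, so $a$ has equal entries within each pair. The substitution $(x_1,x_2)\mapsto(x_1,-x_2)$ shows that $U_{-t}(z)=U_t(\pi z)$, where $\pi$ interchanges only the pairs belonging to the second block. Since $\pi a=a$, we obtain $G_a(-t)=G_a(t)$.

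By Proposition~\ref{prop:convex}, $G_a$ is convex as well as even, so it is nondecreasing on $[0,1]$. Hence
\[
\log U_{t_2}(z^*)-a^\top z^*=G_a(t_2)\geqslant G_a(t_1)\geqslant\log U_{t_1}(z^*)-a^\top z^*,
\]
that is,
\begin{equation}\label{eq:mono}
U_{t_2}(z^*)\geqslant U_{t_1}(z^*).
\end{equation}

Now let $A$ and $B$ be finite intersections of symmetric slabs. Then $A\times B=\{x:v_j^\top x\leqslant1,\ j\leqslant m\}$ for vectors as above. Fix $\rho>0$. Apply \eqref{eq:mono} to the matrices $\epsilon\Sigma_t$ and the vectors $v_j/\epsilon$, with $y_j^*=1/\epsilon$ and $s^*=\rho/\epsilon$. It shows that
\[
|\Sigma_t|^{-1/2}\int\Phi\Big(\frac{\rho-x^\top\Sigma_t^{-1}x}{\epsilon}\Big)\prod_{j=1}^m\Phi\Big(\frac{1-v_j^\top x}{\epsilon}\Big)dx
\]
is nondecreasing in $t\in[0,1]$. Letting $\epsilon\downarrow0$, dominated convergence gives the same for
\begin{equation}\label{eq:ball}
|\Sigma_t|^{-1/2}\,\mathrm{vol}\{x\in A\times B:\ x^\top\Sigma_t^{-1}x\leqslant\rho\}.
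\end{equation}

Every nonempty closed symmetric convex set is a countable intersection of symmetric slabs, and the boundary of a convex set is a null set. So \eqref{eq:ball} is nondecreasing for all symmetric convex $A$ and $B$. Finally, a nonincreasing generator vanishes at infinity. Outside a countable set, it can be written as $\psi(q)=\int\mathbf{1}\{q\leqslant\rho\}\,\mu(d\rho)$ for a nonnegative measure $\mu$ on $(0,\infty)$. The integral of \eqref{eq:ball} with respect to $\mu$ is $P_{\Sigma_t}(A\times B)$, and the theorem follows. \qed

\end{document}
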